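\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[left=2.3cm,top=3cm,right=2.3cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{informal}{Informal version of Theorem \ref{main}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\vv}{\mathsf{v}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fii}{\varphi}
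\newcommand{\udim}{\overline{\dim}_{\mathrm B}}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title[Furstenberg's intersection inequality on tori]{Furstenberg's intersection inequality for non-conformal toral endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of Furstenberg's intersection conjecture for totally irreducible expanding endomorphisms of the $d$-torus, without assuming conformality or commutativity. If two such maps have no conjugate powers, then their closed invariant sets $X$ and $Y$ satisfy $\udim(X\cap g(Y))\le\max\{0,\dim X+\dim Y-d\}$ for every invertible affine map $g$. The intersection has dimension zero unless $X-g(Y)$ has dimension $d$. We deduce this from a theorem on all slices and linear images of products of invariant sets of irreducible hyperbolic endomorphisms with multiplicatively independent eigenvalues.
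\end{abstract}

\maketitle

\section{Introduction}

Dynamical systems that are arithmetically unrelated are expected to share no geometric structure. One way to test this is to intersect their invariant sets. For sets in general position the codimensions add up, and a larger intersection reveals a common pattern. Furstenberg \cite{Furstenberg} conjectured that if $p$ and $q$ are multiplicatively independent integers, and $X$ and $Y$ are closed subsets of the circle invariant under $\times p$ and $\times q$, then
\[
  \dim(X\cap g(Y))\le\max\{0,\dim X+\dim Y-1\}
\]
for every invertible affine map $g$. Here and below $\dim$ is the Hausdorff dimension and $\udim$ is the upper box dimension. The conjecture was proved by Shmerkin \cite{Shmerkin} and Wu \cite{Wu}; see also Austin \cite{Austin}. Its companion, the sumset conjecture, had been settled by Hochman and Shmerkin \cite{HochmanShmerkin}.

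Much of the $\times p,\times q$ theory has been extended to endomorphisms of $\T^d=\R^d/\Z^d$. Berend \cite{Berend} did this for jointly invariant sets, Einsiedler and Lindenstrauss \cite{EinsiedlerLindenstrauss} for jointly invariant measures, Host \cite{Host} for equidistribution, and recently Hochman \cite{Hochman2026} for density of typical orbits. For the intersection problem there is an additional obstacle. A toral endomorphism usually expands at several different rates, so its invariant sets are self-affine rather than self-similar.

Corso and Shmerkin \cite{CorsoShmerkin} developed the $L^q$ theory of dynamically driven self-similar measures in $\R^d$ and obtained slicing theorems for products of $\times p_j$-invariant subsets of the circle. Shmerkin and Usuki \cite{ShmerkinUsuki} proved slicing theorems for non-homogeneous self-similar sets. In both works the pieces of a measure are rescaled by similarities. In the self-affine case, Algom \cite{Algom} and Algom and Wu \cite{AlgomWu} bounded slices and certain intersections of Bedford--McMullen carpets, and Py\"or\"al\"a \cite{Pyorala} studied convolutions of planar self-affine measures. Rapaport \cite{Rapaport2023,Rapaport2026} computed the dimension of diagonal self-affine sets and measures. As far as we know, Furstenberg's inequality has not been established for any pair of irreducible endomorphisms with several expansion rates. In this article we determine exactly which totally irreducible expanding pairs satisfy it.

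An invertible real matrix with integer entries is {\bf irreducible} if its characteristic polynomial is irreducible over $\mathbb Q$, and {\bf totally irreducible} if all its positive powers are irreducible. It is {\bf hyperbolic} if no eigenvalue has modulus one, and {\bf expanding} if all eigenvalues have modulus greater than one. An {\bf invariant set} of such a matrix $A$ is a non-empty closed set $X\subset\T^d$ with $AX=X$. If $A$ is expanding, we only require $AX\subset X$. We identify $X$ with the set of its representatives in $[0,1)^d$. Two non-zero complex numbers $a,b$ are {\bf multiplicatively independent} if $a^k=b^l$ with $k,l\in\Z$ forces $k=l=0$.

The general result needs some notation, so we first describe it in words.

\begin{informal}
Let $X$ be a product of invariant sets of irreducible hyperbolic matrices whose eigenvalues are pairwise multiplicatively independent. For every linear map $\Pi$,
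\begin{itemize}
\item[(1)] the dimension of $\Pi X$ is the value of an explicit linear program, determined by the entropies, the eigenvalues, and the position of the kernel of $\Pi$;
\item[(2)] the dimension of every fiber $X\cap\Pi^{-1}(z)$ is at most the largest excess of dimension on a sum of stable and unstable spaces whose image $X$ fills.
\end{itemize}
\end{informal}

For two expanding maps this gives the following dichotomy.

\begin{theorem}\label{thm:expanding}
Let $A$ and $B$ be totally irreducible expanding $d\times d$ integer matrices such that $A^k$ is not conjugate to $B^l$ for any $k,l\ge1$. If $X$ is an invariant set of $A$ and $Y$ is an invariant set of $B$, then
\begin{equation}\label{eq:furstenberg}
  \udim(X\cap g(Y))\le\max\{0,\dim X+\dim Y-d\}
\end{equation}
for every invertible affine map $g\colon\R^d\to\R^d$. Moreover, $\udim(X\cap g(Y))=0$ whenever $\dim(X-g(Y))<d$.

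Conversely, if some positive powers of two totally irreducible expanding matrices are conjugate, then \eqref{eq:furstenberg} fails for some $X$, $Y$, and $g$.
\end{theorem}

The case $d=1$ is the theorem of Shmerkin and Wu. In higher dimensions there is no restriction on the moduli of the eigenvalues or on the relative position of the eigenspaces. The second assertion is then not a consequence of the first: the sumset formula $\dim(X-Y)=\min\{d,\dim X+\dim Y\}$ can fail, and all translates can meet in dimension zero even though $\dim X+\dim Y>d$; see Example \ref{ex:jump}. A version for hyperbolic maps, which covers pairs of commuting automorphisms of $\T^3$ coming from non-Galois cubic fields, is Corollary \ref{cor:hyperbolic}.

Furstenberg was led to the intersection problem by the question whether the two orbits of a point can both be small. We obtain the following answer up to a zero-dimensional set. The proofs of Theorem \ref{thm:expanding} and of the corollary are in \S\ref{sec:discussion}.

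\begin{corollary}\label{cor:orbits}
Let $A$ and $B$ be as in the first part of Theorem \ref{thm:expanding}. Then
\[
  \dim\overline{\{A^nx:n\ge0\}}+\dim\overline{\{B^nx:n\ge0\}}\ge d
\]
for all $x\in\T^d$ outside a set of Hausdorff dimension zero.
\end{corollary}

\section{Preliminaries}

We write $H$ for Shannon entropy, $I$ for mutual information, and $\|\cdot\|$ for the total variation norm of a measure. Logarithms are natural and $\BB$ is the closed unit ball. The value of the constant $C$ may change from line to line.

\subsection{Digit systems}\label{sec:digits}
Let $E=\bigoplus_{i\in\II}E_i$ be a finite orthogonal sum in which each $E_i$ is $\R$ or $\C$. Vectors of $E$ are multiplied coordinatewise, and all dimensions and linear maps are real. Fix {\bf multipliers} $a=(a_i)\in E$ with $\chi_i=\log|a_i|>0$, and put $\chi=\min_i\chi_i$. Let $\hat\II$ be obtained from $\II$ by adding a second copy of each complex index. The coordinate of a vector at the second copy is, by definition, the conjugate of its coordinate at the first. We always assume that
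\begin{equation}\label{eq:independent}
  \text{the numbers $a_i$, $i\in\hat\II$, are pairwise multiplicatively independent.}
\end{equation}
Fix also a partition $\CC$ of $\II$ into {\bf blocks}. For $J\subset\II$ let $E_J=\bigoplus_{i\in J}E_i$. For $S\subset\CC$ let $E^S=\bigoplus_{c\in S}E_c$, and let $P_S$ be the orthogonal projection onto $E^S$.

A {\bf digit system} is a choice of non-empty finite sets $D_c\subset E_c$, $c\in\CC$. Let the digits $\xi_{c,k}$ be independent and uniformly distributed in $D_c$. The {\bf natural measure} $\mu$ is the law of $\sum_{c}\sum_{k\ge0}a^{-k}\xi_{c,k}$. Given numbers $h_c\ge0$, the system is {\bf $(h_c)$-separated} if there is $C$ such that, for all $c\in\CC$, $i\in c$, and $n\ge1$, the atoms of the random variable
\[
  \sum_{k=0}^{n-1}a_i^{-k}(\xi_{c,k})_i
\]
have mass at most $e^{-h_cn}$ and are at least $e^{-Cn}$ apart.

\subsection{Boxes and the linear program}\label{sec:boxes}
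Let $\Pi\colon E\to V$ be a linear map onto a Euclidean space. We order $[0,\infty)^\II$ coordinatewise and write $[s,t]$ for order intervals. For $s\in[0,\infty)^\II$ put
\[
  R(s)=\{x\in E:|x_i|\le e^{-s_i}\text{ for all }i\},\qquad
  n_c(s)=\max_{i\in c}\frac{s_i}{\chi_i},\qquad
  \hh(s)=\sum_{c}h_cn_c(s).
\]
The digits with $k\ge n_c(s)$ contribute a vector of $CR(s)$ to the series defining $\mu$.

Let $s^{(1)}<s^{(2)}<\cdots$ be the distinct coordinates of $s$, and let $\II_l=\{i:s_i=s^{(l)}\}$. Let $V^l$ be the orthogonal complement of $\Pi E_{\II_1\cup\dots\cup\II_{l-1}}$ in $\Pi E_{\II_1\cup\dots\cup\II_l}$, and let $\pi_l$ be the orthogonal projection onto $V^l$. Let $\Lambda(s)$ act on $V^l$ as multiplication by $e^{-s^{(l)}}$. Since $\pi_l\Pi E_{\II_l}=V^l$ and $\pi_{l'}\Pi E_{\II_l}=\{0\}$ for $l'>l$, induction on $l$ gives
\begin{equation}\label{eq:ellipsoid}
  C^{-1}\Lambda(s)\BB\subset\Pi R(s)\subset C\Lambda(s)\BB
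\end{equation}
with $C$ independent of $s$. Define
\[
  \vv(s)=\sum_ls^{(l)}\dim V^l\qquad\text{and}\qquad\Psi=\hh-\vv.
\]
Finally, let
\begin{equation}\label{eq:LP}
  \Delta(\Pi)=\max\Bigl\{\sum_{i\in\II}y_i:\ y_i\ge0,\ \ \sum_{i\in c}\chi_iy_i\le h_c\ \ (c\in\CC),\ \ \sum_{i\in J}y_i\le\dim\Pi E_J\ \ (J\subset\II)\Bigr\}.
\end{equation}
The next lemma is a standard piece of polymatroid duality; compare \cite{Edmonds}.

\begin{lemma}\label{lem:LP}
The function $\Psi$ is convex, piecewise linear, and positively homogeneous. Moreover, $\Delta(\Pi)=\dim V+\min\{\Psi(s):s\in[0,1]^\II\}$.
\end{lemma}

\begin{proof}
Let $\mathcal P$ and $\mathcal P'$ be the sets of $y\ge0$ satisfying, respectively, the constraints indexed by $c$ and by $J$ in \eqref{eq:LP}. Clearly $\hh(s)=\max_{y\in\mathcal P}\sum s_iy_i$. For $s\in[0,1]^\II$ and $y'\in\mathcal P'$,
\[
  \sum_i(1-s_i)y_i'=\int_0^1\sum_{s_i<\tau}y_i'\,d\tau\le\int_0^1\dim\Pi E_{\{i:s_i<\tau\}}\,d\tau=\dim V-\vv(s).
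\]
Equality holds if we choose a basis of $V$ greedily from the spaces $\Pi E_i$, in order of increasing $s_i$, and let $y_i'$ count the vectors taken from $\Pi E_i$. Hence $\vv$ is a minimum of finitely many linear functions, which proves the first claim. By the minimax theorem,
\[
  \dim V+\min_{[0,1]^\II}\Psi=\max_{y\in\mathcal P,\,y'\in\mathcal P'}\ \min_{s}\sum_i\bigl(s_iy_i+(1-s_i)y_i'\bigr)=\max_{y\in\mathcal P,\,y'\in\mathcal P'}\sum_i\min\{y_i,y_i'\}.
\]
This equals $\Delta(\Pi)$, since the coordinatewise minimum of $y$ and $y'$ lies in $\mathcal P\cap\mathcal P'$.
\end{proof}

\subsection{Coding of invariant sets}\label{sec:coding}
Let $A_1,\dots,A_r$ be irreducible hyperbolic matrices, and let $X_j\subset\T^{d_j}$ be an invariant set of $A_j$. Put $X=X_1\times\dots\times X_r$ and $E=\R^{d_1}\oplus\dots\oplus\R^{d_r}$. Split each $\R^{d_j}$ into invariant lines and planes $E_i$, identified with $\R$ or $\C$ so that $A_j$ acts by multiplication, and use the inner product that makes them orthogonal. The blocks correspond to the non-zero unstable and stable spaces of the matrices $A_j$. On an unstable block $a_i$ is the eigenvalue of $A_j$, and on a stable block it is the inverse of that eigenvalue. If $c$ belongs to $A_j$, then $h_c$ is the topological entropy of $A_j$ on $X_j$. Condition \eqref{eq:independent} now says that the $d_1+\dots+d_r$ eigenvalues are pairwise multiplicatively independent.

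\begin{lemma}\label{lem:coding}
For every $\eps>0$ there are an integer $M\ge1$ and a digit system with multipliers $a^M$ and natural measure $\mu$ such that
\begin{enumerate}
\item $\#D_c\le e^{M(h_c+\eps)}$, and the system is $(M\max\{h_c-\eps,0\})$-separated;
\item every point of $X$ has the form $\sum_c\sum_{k\ge0}a^{-Mk}\xi_{c,k}$ with $\xi_{c,k}\in D_c$;
\item there is a non-zero finite measure $\nu$ on $X$ with $\nu(F)\le e^{6r\eps Mn}\mu(F+Ce^{-\chi Mn}\BB)$ for all large $n$ and all closed sets $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in one factor, omit the index $j$, and write $h$ for the entropy. Let $\tilde x\in[0,1)^d$ represent $x\in\T^d$, and denote unstable and stable components by the superscripts $\mathrm u$ and $\mathrm s$. Put
\[
  b(x)=A^M\tilde x-\widetilde{A^Mx}\in\Z^d\qquad\text{and}\qquad D=\{b(x):x\in X\}.
\]
If $(x_k)$ is an orbit of $A^M$ in $X$ and $b_k=b(x_k)$, then
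\begin{equation}\label{eq:series}
  \tilde x_0^{\mathrm u}=\sum_{k\ge0}A^{-Mk}(A^{-M}b_k)^{\mathrm u}\qquad\text{and}\qquad
  \tilde x_0^{\mathrm s}=-\sum_{k\ge0}A^{Mk}b_{-k-1}^{\mathrm s}.
\end{equation}
Backward orbits are needed only when $A$ is not expanding, and then they exist because $AX=X$. Thus (2) holds with the digit sets $(A^{-M}D)^{\mathrm u}$ and $-D^{\mathrm s}$.

For $v\in\Z^d\setminus\{0\}$, irreducibility makes $\det(v,Av,\dots,A^{d-1}v)$ a non-zero integer. This determinant is a constant times the product of the coordinates of $v$ in a complex eigenbasis. Hence
\begin{equation}\label{eq:liouville}
  |v_i|\ge C^{-1}|v|^{1-d}\qquad\text{for every }i.
\end{equation}
In particular, each digit set has $\#D$ elements.

Fix a small radius. For large $M$ we can cover $X$ by $e^{M(h+\eps/2)}$ Bowen balls for $A$ of this radius and of length $M+1$. If $y$ lies in the ball with center $x$, then $\tilde y=\tilde x+w+v$, where $|A^Mw|\le1$ and $v\in\Z^d$ is bounded. So $b(y)=A^M(\tilde x+v)+O(1)$ takes a number of values bounded independently of $M$. This gives $\#D\le e^{M(h+\eps)}$ for large $M$. By \eqref{eq:series}, the map $(x_k)\mapsto(b_k)$ is an equivariant Borel injection of the inverse limit of $(X,A^M)$ into $D^\Z$. The variational principle therefore gives $\#D\ge e^{Mh}$.

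The finite sums in the definition of separation are the coordinates of $A^{-Mn}v$ in the unstable case, and of $-v$ in the stable case after reversing the word, where $v=\sum_{k<n}A^{M(n-1-k)}b_k\in\Z^d$. By \eqref{eq:liouville}, each coordinate determines $v$, and its distinct values are $e^{-Cn}$ apart. The vectors $(A^{-M}b)^{\mathrm u}$ and $b^{\mathrm s}$, $b\in D$, are bounded independently of $M$. Thus $b_0=(A^{-M(n-1)}v)^{\mathrm u}+O(1)$, and $v$ determines $b_0$ up to $L$ choices, with $L$ independent of $M$. By induction, each $v$ comes from at most $L^n$ words. The atoms have mass at most $(L/\#D)^n$, and (1) follows for large $M$.

Finally, take an ergodic measure of entropy at least $M(h-\eps)$ on the inverse limit and push it to $D^\Z$. The Shannon--McMillan--Breiman theorem holds along the intervals $[-n,n)$; see \cite{Lindenstrauss}. So there is a set of positive measure on which, for all $n$ beyond a fixed bound, the cylinder $[b_{-n}\dots b_{n-1}]$ has mass at most
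\[
  e^{-2nM(h-2\eps)}\le e^{6\eps Mn}(\#D)^{-2n}.
\]
Restrict the measure to this set, map it to $X$ by \eqref{eq:series}, and let $\nu$ be the product over the $r$ factors. The same series map the uniform Bernoulli measures to $\mu$, and the cylinders above determine the sum up to $Ce^{-\chi Mn}$. This proves (3).
\end{proof}

\subsection{Graded maps and windows}\label{sec:graded}
The limits of our magnifications will have the following form. Fix an $(h_c)$-separated digit system and numbers $\ell_c>0$. The {\bf rate} of $i\in c$ is $\rho_i=\chi_i/\ell_c$. Let $V=\bigoplus_{\rho>0}V_\rho$ be an orthogonal splitting of a Euclidean space, and let $\Lambda_\tau$ act on $V_\rho$ by $e^{-\rho\tau}$. A linear map $\Pi\colon E\to V$, not necessarily onto, is {\bf graded} if $\Pi E_i\subset V_{\rho_i}$ for all $i$. For such a map put
\[
  \beta_S=\sum_{c\notin S}\frac{h_c}{\ell_c}+\wt(\Pi E^S),\qquad
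  \beta=\beta(\Pi)=\min_{S\subset\CC}\beta_S,
\]
where $\wt(V')=\sum_\rho\rho\dim(V'\cap V_\rho)$.

A {\bf phase} is a vector $\theta\in E$ for which there are $\tau_c\in\R$ with $|\theta_i|=e^{-\rho_i\tau_c}$ for all $i\in c$. Given a phase, the {\bf time} of a position $(c,k)\in\CC\times\Z$ is $\tau_c+k\ell_c$. For a bounded interval $J$, called a {\bf window}, let $\Omega_J$ be the set of words $\xi$ that assign a digit $\xi_{c,k}\in D_c$ to each position with time in $J$. The {\bf value} of a word is
\[
  Z(\xi)=\Pi\Bigl(\theta\sum_{c,k}a^{-k}\xi_{c,k}\Bigr).
\]
If $J\subset[\tau,\infty)$, then $Z(\xi)\in C\Lambda_\tau\BB$. Replacing $\theta$ by $\theta^\tau=(e^{\rho_i\tau}\theta_i)_i$ lowers all times by $\tau$ and applies $\Lambda_\tau^{-1}$ to all values.

Fix orthonormal coordinates in each $V_\rho$. Let $\QQ_\tau$ be the partition of $V$ into dyadic boxes whose sides in $V_\rho$ have length $2^{-\lceil\rho\tau/\log2\rceil}$, and let $\QQ_\tau z$ be the cell containing $z$. These partitions are nested. Moving a random vector by an element of $C\Lambda_\tau\BB$, or by a vector that is fixed by the conditioning, changes its entropy with respect to $\QQ_\tau$ by $O(1)$. We use this without comment. The implied constants depend only on the data above and on an upper bound for the norm of $\Pi$. They do not depend on phases or windows.

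Fix $p>1$. For a random word $\xi\in\Omega_{[\sigma,\tau)}$ with an arbitrary law, define its {\bf deficiency} and its {\bf cost} by
\[
  \kappa(\xi)=\log\#\Omega_{[\sigma,\tau)}-H(\xi)\ge0\qquad\text{and}\qquad
  \Phi(\xi)=H(\QQ_\tau Z(\xi))+p\,\kappa(\xi).
\]
Let $\fii_T(\theta)$ be the infimum of the cost over all laws on $\Omega_{[0,T)}$. This is the usual variational expression for the R\'enyi entropy of order $p/(p-1)$. Put $\fii_T=\fii_T(\Pi)=\inf_\theta\fii_T(\theta)$. By rescaling, every random word on $[\sigma,\tau)$ satisfies
\begin{equation}\label{eq:rescale}
  \Phi(\xi)\ge\fii_{\tau-\sigma}(\theta^\sigma)-O(1).
\end{equation}

\begin{lemma}\label{lem:split}
Split a random word $(\xi,\eta)$ on $[0,T)$ into its parts on $[0,N)$ and $[N,T)$, and put $W=Z(\xi)$ and $U=Z(\eta)$. Then
\[
  \Phi(\xi,\eta)\ge\Phi(\xi)+\Phi(\eta)+I\bigl(\xi;\QQ_T(W+U)\mid\QQ_NW\bigr)+(p-1)I(\xi;\eta)-O(1).
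\]
\end{lemma}

\begin{proof}
The cell $Y=\QQ_T(W+U)$ determines $\QQ_NW$ up to $O(1)$ choices, so
\[
  I(\xi;Y)\ge H(\QQ_NW)+I(\xi;Y\mid\QQ_NW)-O(1).
\]
Also $H(Y\mid\xi)\ge H(\QQ_TU\mid\xi)-O(1)\ge H(\QQ_TU)-I(\xi;\eta)-O(1)$. Add these inequalities and use $\kappa(\xi,\eta)=\kappa(\xi)+\kappa(\eta)+I(\xi;\eta)$.
\end{proof}

In particular,
\begin{equation}\label{eq:super}
  \fii_{\sigma+\tau}(\theta)\ge\fii_\sigma(\theta)+\fii_\tau(\theta^\sigma)-O(1).
\end{equation}
Since $0\le\fii_T\le C(T+1)$, the limit $\fii=\fii(\Pi)=\lim_{T\to\infty}\fii_T/T$ exists.

\subsection{Idea of the proof}
We bound the $\Pi\mu$-measure of every small ball and deduce the estimates for slices from this. The reduction to such a bound through digit sets follows Shmerkin \cite{Shmerkin}.

When a self-affine set is magnified, its pieces flatten and only their longest directions remain visible. This is the fibered tangent structure described by Bandt and K\"aenm\"aki \cite{BandtKaenmaki} and by K\"aenm\"aki, Koivusalo, and Rossi \cite{KKR}, and used for projections of carpets in \cite{FFS}. Magnifying through balls therefore loses the contribution of the other directions. We magnify instead through the sets $\Pi R(Ns)$, and let the shape $s$ move along a polygonal path. On each edge the flattening leaves a graded map (Lemma \ref{lem:tangent}), and the shape decides which directions survive. The local estimates are then added up, as in the method of local entropy averages \cite{HochmanShmerkin}. The convexity of $\Psi$ provides a path along which nothing is lost (Proposition \ref{prop:frostman}).

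For graded maps we prove that $\fii\ge\beta$ (Proposition \ref{prop:graded}). The outline is that of Hochman \cite{Hochman2014,Hochman2015}, Shmerkin \cite{Shmerkin}, and Corso and Shmerkin \cite{CorsoShmerkin}: a loss of entropy, together with exponential separation, forces saturation along a line, and one then projects along this line. A worst case over all phases is also used in \cite{ShmerkinUsuki}, and non-conformal partitions are used in \cite{Rapaport2023}. Since our dilations are not similarities, we do not appeal to the existing $L^q$ theorems. We obtain the saturation directly from the two mutual information terms in Lemma \ref{lem:split}.

\section{Main result}

In the statement we use the blocks and the entropies $h_c$ of \S\ref{sec:coding}.

\begin{theorem}\label{main}
Let $A_1,\dots,A_r$ be irreducible hyperbolic integer matrices whose eigenvalues, listed all together, are pairwise multiplicatively independent. Let $X_j$ be an invariant set of $A_j$, let $X=X_1\times\dots\times X_r$, and let $\Pi$ be any linear map defined on $E$.
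\begin{enumerate}
\item The Hausdorff and box dimensions of $\Pi X$ both equal $\Delta(\Pi)$.
\item Call $S\subset\CC$ {\bf filling} if $\dim\Pi P_SX=\dim\Pi E^S$. Then, for every $z$,
\[
  \udim\bigl(X\cap\Pi^{-1}(z)\bigr)\le\Theta:=\max\{\dim P_SX-\dim\Pi E^S:S\text{ is filling}\}.
\]
More precisely, for every $\eps>0$ and all small $\delta$, every fiber can be covered by $\delta^{-\Theta-\eps}$ balls of radius $\delta$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:additive}
The empty set is filling, so $\Theta\ge0$. By (1), all the dimensions in (2) can be computed from \eqref{eq:LP}. For $\Pi=P_S$ the program splits over the blocks, so $\dim P_SX=\sum_{c\in S}\dim P_{\{c\}}X$. Each summand is the usual Lyapunov dimension: the entropy $h_c$ is spent on the directions of $c$ in order of increasing $\chi_i$.
\end{remark}

\begin{remark}\label{rem:independent}
The independence assumption holds for $A$ and $B$ as in the first part of Theorem \ref{thm:expanding}. Indeed, a non-trivial relation between two of their eigenvalues can be written as $a^k=b^l$ with $k,l\ge1$. If $a$ belongs to $A$ and $b$ to $B$, then the irreducible characteristic polynomials of $A^k$ and $B^l$ coincide, so these matrices are conjugate. If $a\ne b$ both belong to $A$, then $A^k$ and $A^l$ have the same characteristic polynomial. Their determinants show that $k=l$, and then $A^k$ has a repeated eigenvalue, which is impossible. The same applies to $B$.
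\end{remark}

Until the end of Proposition \ref{prop:graded} we work with a graded map $\Pi$ as in \S\ref{sec:graded}. The first lemma finds a phase that is almost extremal and at which the values of words are well separated.

\begin{lemma}\label{lem:phase}
There is an integer $K\ge2$ such that, for every large integer $N$ and $T=KN$, some phase $\theta$ satisfies $\fii_T(\theta)\le\fii T+o(N)$ and
\begin{equation}\label{eq:separated}
  H(\QQ_TZ(\xi))+\kappa(\xi)\ge\beta N-O(1)
\end{equation}
for every random word $\xi\in\Omega_{[0,N)}$.
\end{lemma}

\begin{proof}
Call an index $i$ visible if $\Pi E_i\ne\{0\}$. Given $K_1>0$, call a phase bad if there are two words in $\Omega_{[0,N]}$ whose sums $\sum a^{-k}\xi_{c,k}$ differ in a visible coordinate, but whose values are at distance at most $e^{-K_1N}$. As the window is closed, the bad phases form a closed set.

Choose $K$ so that the cells of $\QQ_{KN}$ have diameter less than $e^{-K_1N}$. If $\theta$ is not bad, then $\QQ_TZ(\xi)$ determines all visible coordinates of the sum. Let $S$ be the set of blocks with no visible index. By separation, the proportion of words in $\Omega_{[0,N)}$ with value in a given cell is at most $Ce^{-\beta_SN}$. Hence $H(\xi\mid\QQ_TZ(\xi))\le\log\#\Omega_{[0,N)}-\beta N+O(1)$, which is \eqref{eq:separated}. It remains to find an almost extremal phase that is not bad.

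The phases form a multiplicative group $G$. Let $\Gamma$ be the subgroup generated by the vectors that equal $a$ on one block and $1$ elsewhere. Multiplication by $\Gamma$ only relabels positions, so we may regard phases as points of the compact group $G/\Gamma$. The closure $\mathcal K$ of $\{(e^{\rho_i\tau})_i:\tau\in\R\}$ in $G/\Gamma$ is a torus. Let $\mathfrak k\subset E$ be its Lie algebra. We claim that there is $\omega\in\mathfrak k$ such that
\begin{equation}\label{eq:omega}
  \omega_i\ne\omega_j\quad\text{whenever $i,j\in\hat\II$ are distinct and have the same rate.}
\end{equation}
A real vector space is not a finite union of proper subspaces, so otherwise there is one such pair with $\omega_i=\omega_j$ for all $\omega\in\mathfrak k$. For every $\tau$, the vector $(e^{\rho_i\tau})_i$ is the product of an element of $\Gamma$ and of $e^\omega$, with $\omega$ in a fixed bounded subset of $\mathfrak k$. Comparing the coordinates $i$ and $j$ for large $\tau$ gives $a_i^k=a_j^l$ with $k,l>0$. This contradicts \eqref{eq:independent}.

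We now use the Tur\'an--Nazarov inequality \cite{Nazarov}. It states that if $P(t)=\sum_{j=1}^nz_je^{\omega_jt}$ with $z_j,\omega_j\in\C$, and $F\subset[0,1]$ has Lebesgue measure $|F|>0$, then
\[
  \sup_{[0,1]}|P|\le e^{\max|\operatorname{Re}\omega_j|}\,(C/|F|)^{n-1}\sup_F|P|.
\]
For fixed distinct exponents, $\sup_{[0,1]}|P|$ is comparable to $\max|z_j|$. So the set where $|P|\le\delta$ has measure at most $C(\delta/\max|z_j|)^{1/n}$.

Fix $\theta$ in a compact set of representatives for $G/\Gamma$. For the phases $e^{t\omega}\theta$, $t\in[0,1]$, all positions with time in $[0,N]$ satisfy $-C\le k\le CN$. Hence there are at most $e^{CN}$ differences $v$ of two sums, and each non-zero coordinate of $v$ has modulus at least $e^{-CN}$. Suppose that $v_i\ne0$ for a visible $i$. Apply to $\Pi(e^{t\omega}\theta v)$ a fixed linear functional that factors through $V_{\rho_i}$ and does not vanish on $\Pi E_i$. The result is a sum $P(t)$ over the indices $j\in\hat\II$ of rate $\rho_i$. Its exponents are distinct by \eqref{eq:omega}, and $|z_i|\ge e^{-CN}$. Summing over $v$ and $i$, we can choose $K_1$, independently of $N$ and $\theta$, so that
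\[
  |\{t\in[0,1]:e^{t\omega}\theta\text{ is bad}\}|\le\tfrac14.
\]
A probability measure invariant under the flow $\theta\mapsto\theta^\tau$ is invariant under $\mathcal K$. It therefore gives the bad set mass at most $\frac14$. The bad set is closed, so by taking weak limits of orbit averages we see that every sufficiently long orbit segment spends at least half of its time outside it.

Let $\fii_T^*\ge\fii_T$ be the infimum of $\fii_T(\theta)$ over the phases that are not bad. For large $L$ choose $\theta$ with $\fii_L(\theta)\le\fii_L+1$. Cut $[0,L)$ at the points of $\sigma+T\Z$, apply \eqref{eq:super}, and average over $\sigma\in[0,T)$. Dividing by $L$ and letting $L\to\infty$ gives
\[
  \fii T\ge\tfrac12(\fii_T+\fii_T^*)-O(1).
\]
Since $\fii_T=\fii T+o(T)$, we conclude that $\fii_T^*\le\fii T+o(N)$.
\end{proof}

The next lemma converts small mutual information into approximate invariance along a line. Let $\lambda_\tau$ be the normalized Lebesgue measure on $\Lambda_\tau\BB$. It satisfies
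\begin{equation}\label{eq:smooth}
  \|\lambda_\tau*\delta_z-\lambda_\tau\|\le C|\Lambda_\tau^{-1}z|.
\end{equation}
We say that a probability measure $\nu$ on $V$ is {\bf $\eps$-saturated} on $[\sigma,\tau)$ if there are $\rho$ and a unit vector $v\in V_\rho\cap\Pi E$ such that
\[
  \|\nu*\lambda_\tau*\delta_{t\Lambda_\sigma v}-\nu*\lambda_\tau\|\le\eps\qquad\text{for all }t\in[0,1].
\]

\begin{lemma}\label{lem:saturation}
Let $\gamma>0$ and let $K\ge2$ be an integer. For every large $N$, with $T=KN$, let $W$ and $U$ be finitely valued random vectors in $\Pi E$ such that
\[
  I(W;U)=o(N),\qquad I\bigl(W;\QQ_T(W+U)\mid\QQ_NW\bigr)=o(N),\qquad H(\QQ_TW\mid\QQ_NW)\ge\gamma N-o(N).
\]
Choose $k\in\{N,\dots,T-1\}$ uniformly and independently, let $Q=\QQ_kW$, and let $U_Q$ be the law of $U$ given $W\in Q$. Then there is $c_0>0$ with the following property. For all integers $m\ge1$, all $\eps>0$, and all large $N$, there is an integer $q\ge m$, bounded independently of $N$, such that $U_Q$ is $\eps$-saturated on $[k-q,k-q+m)$ with probability at least $c_0$.
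\end{lemma}

\begin{proof}
Write $W_k=\QQ_kW$. Given $k$ and $Q$, let $W'$ and $W''$ be independent samples from the law of $W$ given $W\in Q$. Put $w=W'-W''$ and $\hat w=\Lambda_k^{-1}w$, so that $|\hat w|\le C$. We show that $\hat w$ is often not small, that $w$ almost preserves $U_Q$, and that at a coarser scale the multiples of $w$ trace out a segment in a single $V_\rho$.

For fixed $j\ge1$, telescoping gives
\[
  \sum_{k=N}^{T-1}H(W_{k+j}\mid W_k)\ge j\bigl(H(W_T)-H(W_{N+j})\bigr)\ge j\gamma N-o(N).
\]
On the other hand, $H(W_{k+j}\mid W_k)=H(\QQ_{k+j}W'\mid Q,W'')$ for each $k$. Given $W''$, the cell $\QQ_{k+j}W'$ has $O(1)$ possible values if $|\Lambda_{k+j}^{-1}w|\le1$, and at most $e^{Cj}$ in any case. Averaging over $k$, we get
\[
  j\gamma/K-o(1)\le C+Cj\,\PP(|\Lambda_{k+j}^{-1}w|>1).
\]
Fixing a large $j$, we find $c_0,c_1>0$ such that, for large $N$,
\begin{equation}\label{eq:notsmall}
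  \PP(|\hat w|\ge c_1)\ge3c_0.
\end{equation}

Next we claim that, for every fixed integer $n\ge0$ and with $\lambda=\lambda_{k-n}$,
\begin{equation}\label{eq:period}
  \EE\,\|U_Q*\lambda*\delta_w-U_Q*\lambda\|\to0\qquad\text{as }N\to\infty.
\end{equation}
Let $j\ge1$ again be arbitrary, and put $Q'=\QQ_{k+j}W'$. Let $Z_Q$ and $Y_Q$ be the laws of $W+U$ and of $Y=\QQ_T(W+U)$ given $W\in Q$, and use the same notation for $Q'$. If $k\le T-j$, then \eqref{eq:smooth} shows that
\[
  \|U_Q*\lambda*\delta_{W'}-Z_Q*\lambda\|\le\|U_Q-U_{Q'}\|+\|Y_{Q'}-Y_Q\|+Ce^{-j/C}.
\]
Here the last term accounts for replacing $W'$ by $W\in Q'$, and for replacing $W+U$ by the center of its $\QQ_T$-cell. By the chain rule,
\[
  \sum_{k=N}^{T-j}\bigl(I(W_{k+j};U\mid W_k)+I(W_{k+j};Y\mid W_k)\bigr)\le j\bigl(I(W;U)+I(W;Y\mid W_N)\bigr)=o(N).
\]
Pinsker's inequality now shows that $\|U_Q-U_{Q'}\|$ and $\|Y_{Q'}-Y_Q\|$ tend to zero in expectation. The same holds with $W''$ in place of $W'$. The triangle inequality gives \eqref{eq:period} when we let first $N$ and then $j$ tend to infinity.

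Fix $m$ and $\eps$, and let $\zeta>0$ be small. The components of $\Lambda_{k-q}^{-1}w$ in the spaces $V_\rho$ are $e^{-q\rho}\hat w_\rho$. If $\hat w\ne0$, then for all but at most $C(\zeta)$ integers $q$ one component is at least $\zeta^{-1}$ times as long as each of the others. Choose $q_0\ge m$ so large that $|\Lambda_{k-q}^{-1}w|\le\zeta$ whenever $q\ge q_0$. By averaging over a long but fixed range of $q\ge q_0$, we find $q$ for which the probability that $w\ne0$ and no component dominates is at most $c_0$.

Suppose that $|\hat w|\ge c_1$ and that some component dominates. Write it as $\vartheta v$, where $v\in V_\rho$ is a unit vector and $\vartheta>0$. Since $\Pi$ is graded, $v\in\Pi E$. Moreover, $\vartheta_0\le\vartheta\le\zeta$ with $\vartheta_0>0$ independent of $N$. For $t\in[0,1]$, the vector $\lfloor t/\vartheta\rfloor\Lambda_{k-q}^{-1}w$ is within $C\zeta$ of $tv$. Hence, with $\lambda=\lambda_{k-q+m}$,
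\[
  \|U_Q*\lambda*\delta_{t\Lambda_{k-q}v}-U_Q*\lambda\|\le\vartheta_0^{-1}\|U_Q*\lambda*\delta_w-U_Q*\lambda\|+Ce^{Cm}\zeta.
\]
Take $\zeta$ so that the last term is at most $\eps/2$. By \eqref{eq:period}, applied to the finitely many possible $n=q-m$, the other term exceeds $\eps/2$ with probability at most $c_0$ when $N$ is large. Together with \eqref{eq:notsmall}, this proves the lemma.
\end{proof}

We now measure what saturation gains. Let $\eta$ be a random word on $[N,T)$ with value $U$, and let $[\sigma,\tau)\subset[N,T)$. Write $\eta'$ and $\eta''$ for the parts of $\eta$ on $[N,\sigma)$ and $[\sigma,\tau)$, and put
\[
  \Phi_{\sigma,\tau}(\eta)=H(\QQ_\tau U\mid\QQ_\sigma U)+p\bigl(\log\#\Omega_{[\sigma,\tau)}-H(\eta''\mid\eta')\bigr).
\]
For a unit vector $v\in V_\rho$, let $\Pi_v$ be $\Pi$ followed by the orthogonal projection onto $v^\perp$. It is again a graded map into $V$.

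\begin{lemma}\label{lem:window}
Let $m=\tau-\sigma$. Then $\Phi_{\sigma,\tau}(\eta)\ge\fii_m(\Pi)-O(1)$. Moreover, there is $\eps(m)>0$ such that if the law of $U$ is $\eps(m)$-saturated on $[\sigma,\tau)$, with vector $v\in V_\rho$, then
\[
  \Phi_{\sigma,\tau}(\eta)\ge\rho m+\fii_m(\Pi_v)-O(1).
\]
\end{lemma}

\begin{proof}
Given $\eta'$, the cell $\QQ_\sigma U$ has $O(1)$ possible values. Thus
\begin{equation}\label{eq:window}
  H(\QQ_\tau U\mid\QQ_\sigma U)\ge H(\QQ_\tau U\mid\eta')-O(1)\ge H(\QQ_\tau Z(\eta'')\mid\eta')-O(1).
\end{equation}
The first claim follows by applying \eqref{eq:rescale} to the conditional laws of $\eta''$ given $\eta'$.

For the second claim, let $G$ have law $\lambda_\tau$ and let $t$ be uniform in $[0,1]$, with $\eta$, $G$, and $t$ independent. The laws of $U+G$ and $U+G+t\Lambda_\sigma v$ differ by at most $\eps(m)$. Each cell of $\QQ_\sigma$ contains at most $Ce^{Cm}$ cells of $\QQ_\tau$. So the conditional entropy of $\QQ_\tau$ given $\QQ_\sigma$ is uniformly continuous in total variation, with a modulus depending only on $m$. Choose $\eps(m)$ so that it changes by at most one. Arguing as in \eqref{eq:window}, we get
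\[
  H(\QQ_\tau U\mid\QQ_\sigma U)\ge H(Y\mid\eta')-O(1),\qquad\text{where }Y=\QQ_\tau\bigl(Z(\eta'')+t\Lambda_\sigma v\bigr).
\]
Let $Z_v$ denote the value of a word for the map $\Pi_v$. The cell $Y$ determines $\QQ_\tau Z_v(\eta'')$ up to $O(1)$ choices, and $H(Y\mid\eta',\eta'')\ge\rho m-O(1)$. Therefore
\[
  H(Y\mid\eta')\ge H(\QQ_\tau Z_v(\eta'')\mid\eta')+\rho m-O(1),
\]
and we conclude by applying \eqref{eq:rescale} to $\Pi_v$.
\end{proof}

\begin{proposition}\label{prop:graded}
For every graded map $\Pi$ and every $p>1$ we have $\fii(\Pi)\ge\beta(\Pi)$. Consequently, for all $\eps,C_1>0$ and all large $T$, a uniformly distributed word $\xi\in\Omega_{[0,T)}$ satisfies
\[
  \PP\bigl(Z(\xi)\in z+C_1\Lambda_T\BB\bigr)\le e^{-(\beta-\eps)T}
\]
for every phase and every $z\in V$.
\end{proposition}

\begin{proof}
If the event has probability $P>0$, then the uniform law conditioned on it has cost at most $-p\log P+O(1)$. So the second claim follows from the first by taking $p$ close to one.

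We prove the first claim by induction on the rank of $\Pi$. If $\Pi=0$, then $\beta=0$. Otherwise, let $\eps>0$. For a unit vector $v\in V_\rho\cap\Pi E$, the map $\Pi_v$ has smaller rank. Also $\wt(\Pi_vE^S)\ge\wt(\Pi E^S)-\rho$ for every $S$, so $\fii(\Pi_v)\ge\beta-\rho$. We need the uniform version of this:
\begin{equation}\label{eq:uniform}
  \rho m+\fii_m(\Pi_v)\ge(\beta-2\eps)m\qquad\text{for all large $m$ and all such $\rho$ and $v$.}
\end{equation}
To see it, fix $v$ and a large constant $C_0$, and take $m_v$ with $\fii_{m_v}(\Pi_v)\ge(\beta-\rho-\eps)m_v+2C_0$. For unit vectors $v'\in V_\rho$ close to $v$, the values of words for $\Pi_v$ and $\Pi_{v'}$ differ by elements of $\Lambda_{m_v}\BB$. Thus $\fii_{m_v}(\Pi_{v'})\ge(\beta-\rho-\eps)m_v+C_0$. Now \eqref{eq:super} gives \eqref{eq:uniform} in a neighborhood of $v$, and compactness gives it for all $v$.

Suppose that $\gamma=\beta-\fii>0$. Take $T=KN$ and $\theta$ from Lemma \ref{lem:phase}, and a random word $(\xi,\eta)$ on $[0,T)$ with cost at most $\fii T+o(N)$, split as in Lemma \ref{lem:split}. We have $\Phi(\xi)\ge\fii N-o(N)$ and $\Phi(\eta)\ge\fii(T-N)-o(N)$. By Lemma \ref{lem:split}, both of its mutual information terms are therefore $o(N)$, and
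\begin{equation}\label{eq:extremal}
  \Phi(\xi)\le\fii N+o(N),\qquad\Phi(\eta)\le\fii(T-N)+o(N).
\end{equation}
Since $p>1$, inequality \eqref{eq:separated} gives
\[
  H(\QQ_TW\mid\QQ_NW)\ge\beta N-\Phi(\xi)-O(1)\ge\gamma N-o(N).
\]
Thus Lemma \ref{lem:saturation} applies. Let $c_0$ be its constant and fix $\eps<c_0\gamma/3$. By \eqref{eq:uniform}, we can choose an integer $m$ so large that the two lower bounds in Lemma \ref{lem:window} are at least $(\fii-3\eps)m$ and $(\beta-3\eps)m$. Let $q$ be given by Lemma \ref{lem:saturation} for $m$ and $\eps(m)$.

For $N+q\le k<T$, let $\Phi_k=\Phi_{k-q,k-q+m}(\eta)$, and let $\eta_k'$ and $\eta_k''$ be the corresponding parts of $\eta$. Let $\Phi_k^Q$ be the same quantity for the law of $\eta$ given $\QQ_kW=Q$. Conditioning reduces entropy and $\QQ_kW$ is a function of $\xi$, so
\[
  \Phi_k\ge\EE\,\Phi_k^Q-p\,I(\eta_k'';\xi\mid\eta_k').
\]
In each residue class of $k$ modulo $m$ the windows are disjoint. The chain rule thus gives $\sum_k\Phi_k\le m\Phi(\eta)$ and $\sum_kI(\eta_k'';\xi\mid\eta_k')\le mI(\eta;\xi)=o(N)$. Applying Lemma \ref{lem:window} to each conditional law, we obtain
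\[
  m\Phi(\eta)\ge m(T-N)(\fii-3\eps+c_0\gamma)-o(N).
\]
This contradicts \eqref{eq:extremal}.
\end{proof}

We return to an $(h_c)$-separated digit system and an arbitrary linear map $\Pi$ onto $V$, with the notation of \S\ref{sec:boxes}. Define
\[
  F(s)=\sup_{z\in V}\Pi\mu\bigl(z+\Pi R(s)\bigr)\qquad\text{and}\qquad f(s)=\liminf_{N\to\infty}-\frac1N\log F(Ns).
\]
The function $f$ is non-decreasing and $f(0)=0$. It is Lipschitz, since $R(Ns)$ can be covered by $Ce^{CN|s-s'|}$ translates of $R(Ns')$.

Let $s'=s+\tau_0u$ with $s,u\in[0,\infty)^\II$ and $\tau_0>0$. The segment from $s$ to $s'$ is {\bf regular} if the order relations among the numbers $t_i$, and among the numbers $t_i/\chi_i$, are the same at all of its interior points $t$. On a regular segment $\hh$ and $\vv$ are affine.

\begin{lemma}\label{lem:tangent}
Let $t$ be an interior point of a regular segment from $s$ to $s'$.
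\begin{enumerate}
\item If $\Psi(t)=\min_{[s,t]}\Psi$, then $f(s')-f(s)\ge\hh(s')-\hh(s)$.
\item If $\Psi(t)=\min_{[t,s']}\Psi$, then $f(s')-f(s)\ge\vv(s')-\vv(s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sets $\II_l$ and the spaces $V^l$ are the same at all interior points, and $u$ takes a constant value $u^{(l)}$ on $\II_l$. Call $i\in c$ leading if $t_i/\chi_i=n_c(t)$. The number $u_i/\chi_i$ is the same for all leading indices of $c$. If it is positive, we call $c$ active and denote this number by $1/\ell_c$.

For $\rho>0$, let $V_\rho$ be the sum of the spaces $V^l$ with $u^{(l)}=\rho$. On the active blocks define $\Pi_0$ to be $\pi_l\Pi$ on $E_i$ if $i\in\II_l$ is leading, and zero on $E_i$ if $i$ is not leading. This is a graded map from the digit system of the active blocks into $\bigoplus_{\rho>0}V_\rho$. Put $\beta=\beta(\Pi_0)$, which is zero if no block is active. We first show that
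\begin{equation}\label{eq:increment}
  f(s')-f(s)\ge\tau_0\beta.
\end{equation}

We may assume that $\beta>0$. Fix a small $\eps\in(0,\beta)$ and a large $T$, and consider the shapes
\[
  t^j=N(s+\eps u)+jTu,\qquad0\le j\le j_N=\lfloor N(\tau_0-2\eps)/T\rfloor.
\]
Define a phase $\theta$, depending on $j$, by $\theta_i=e^{\chi_in_c(t^j)}$ for $i\in c$. The positions with time in $[0,T)$ are exactly those with $n_c(t^j)\le k<n_c(t^{j+1})$. On the active blocks,
\begin{equation}\label{eq:flatten}
  \Lambda(t^j)^{-1}\,\Pi\,\theta^{-1}\to\Pi_0\qquad\text{as $N\to\infty$, uniformly in $j$.}
\end{equation}
Indeed, let $i\in c\cap\II_l$. The $V^{l'}$-component of the map on $E_i$ is $\pi_{l'}\Pi$ multiplied by $\exp((t^j)^{(l')}-\chi_in_c(t^j))$. It vanishes if $l'>l$. The factor equals one if $l'=l$ and $i$ is leading, and it is exponentially small in $N$ in all remaining cases.

Let $x=\sum a^{-k}\xi_{c,k}$ have law $\mu$, and let $x_j$ be the part of the sum with $k<n_c(t^j)$. Fix $z$. By \eqref{eq:ellipsoid}, there is a constant $C_1$, independent of $T$ and $N$, such that the event $\Pi x\in z+\Pi R(Ns')$ implies all the events
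\[
  \mathcal E_j=\{\Pi x_j\in z+C_1\Lambda(t^j)\BB\}.
\]
Also $\PP(\mathcal E_0)\le CF(t^0)\le CF(Ns)$. By \eqref{eq:flatten}, when $N$ is large the vector $\Lambda(t^j)^{-1}\Pi(x_{j+1}-x_j)$ differs by an element of $\Lambda(t^j)^{-1}\Lambda(t^{j+1})\BB$ from the $\Pi_0$-value of a uniform word on $[0,T)$. This word is independent of the digits of $x_j$, and $\Lambda(t^j)^{-1}\Lambda(t^{j+1})$ equals $\Lambda_T$ on $\bigoplus_{\rho>0}V_\rho$. Projecting onto this space and using Proposition \ref{prop:graded}, we see that the conditional probability of $\mathcal E_{j+1}$ given the digits of $x_j$ is at most $e^{-(\beta-\eps)T}$. Hence
\[
  F(Ns')\le CF(Ns)\,e^{-(\beta-\eps)Tj_N}.
\]
Letting $N\to\infty$ and then $\eps\to0$ proves \eqref{eq:increment}.

It remains to estimate $\beta$. Let $\dot\hh=\sum_{c\text{ active}}h_c/\ell_c$ and $\dot\vv=\sum_lu^{(l)}\dim V^l$ be the derivatives of $\hh$ and $\vv$ along the segment. Given a set $S$ of active blocks, let $J$ be the set of their leading indices, and let $u_J$ agree with $u$ on $J$ and vanish elsewhere. For small $\tau>0$, passing from $t$ to $t-\tau u_J$ lowers $\hh$ by $\tau\sum_{c\in S}h_c/\ell_c$. It also places $J\cap\II_l$ ahead of the rest of $\II_l$, and so lowers $\vv$ by
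\[
  \tau\sum_lu^{(l)}\dim\pi_l\Pi E_{J\cap\II_l}=\tau\wt(\Pi_0E^S).
\]
Adding $\tau u$ afterwards raises $\hh$ by $\tau\dot\hh$ and $\vv$ by $\tau\dot\vv$. Therefore
\[
  \Psi(t-\tau u_J)-\Psi(t)=\tau(\beta_S-\dot\hh)\qquad\text{and}\qquad
  \Psi(t+\tau(u-u_J))-\Psi(t)=\tau(\beta_S-\dot\vv).
\]
In case (1) we get $\beta\ge\dot\hh$, and in case (2) we get $\beta\ge\dot\vv$. The claims follow from \eqref{eq:increment}.
\end{proof}

\begin{proposition}\label{prop:frostman}
For every $t\in[0,\infty)^\II$ we have $f(t)\ge\vv(t)+\min_{[0,t]}\Psi$.
\end{proposition}

\begin{proof}
Let $s^*$ minimize $\Psi$ on $[0,t]$. If $s^*\ne0$, then the segment from $0$ to $s^*$ is regular, and by homogeneity Lemma \ref{lem:tangent}(1) applies at its midpoint. So $f(s^*)\ge\hh(s^*)$ in any case. It follows that $s^*$ belongs to the compact set
\[
  \mathcal A=\bigl\{s\in[0,t]:\Psi(s)=\min\nolimits_{[s,t]}\Psi\ \text{ and }\ f(s)\ge\vv(s)+\Psi(s^*)\bigr\}.
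\]
Let $s\in\mathcal A$ maximize $|s|_1=\sum s_i$. It suffices to show that $s=t$.

Suppose not. Among the vectors $u\ge0$ with $|u|_1=1$ that are supported on $\{i:s_i<t_i\}$, choose one that minimizes the one-sided derivative $\Psi'(s;u)$. The minimum $\psi$ is non-negative because $s\in\mathcal A$. For small $\tau_0>0$, the segment from $s$ to $s+\tau_0u$ is regular and lies in $[s,t]$, and $\Psi(s+\tau u)=\Psi(s)+\tau\psi$ on it. If $0\le\tau\le\tau_0$ and $y\in[s+\tau u,t]$, then convexity gives
\[
  \Psi(y)\ge\Psi(s)+\Psi'(s;y-s)\ge\Psi(s)+\psi|y-s|_1\ge\Psi(s+\tau u).
\]
Thus every point of the segment satisfies the first condition in the definition of $\mathcal A$. By Lemma \ref{lem:tangent}(2), the endpoint $s+\tau_0u$ satisfies the second as well. This contradicts the choice of $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $S\subset\CC$, let $X^S=\sum_{c\in S}P_{\{c\}}X$, so that $X\subset X^\CC$. We use $R$, $n_c$, $\hh$, $\vv$, and $\Psi$ for the map $\Pi\colon E^S\to\Pi E^S$, with the multipliers and entropies of \S\ref{sec:coding}. All shapes $s$ below have coordinates in $[0,1]$.

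Given $\eps>0$, take the digit system of Lemma \ref{lem:coding}, and let $\mu_S=P_S\mu$. Its multipliers are $a^M$, so its function $\hh$ differs from ours by $O(\eps)$. In what follows, the constants in $O(\eps)$ do not depend on $M$, and $N$ is large in terms of all other parameters. By Proposition \ref{prop:frostman}, for every fixed $C$ and all $z$,
\begin{equation}\label{eq:upper}
  \Pi\mu_S\bigl(z+C\,\Pi R(Ns)\bigr)\le\exp\Bigl(-N\bigl(\vv(s)+\min_{[0,s]}\Psi-O(\eps)\bigr)\Bigr).
\end{equation}
An {\bf $s$-cylinder} is an event that prescribes the digits $\xi_{c,k}$ with $c\in S$ and $k<Nn_c(s)/M$. The $s$-cylinders are disjoint, and
\begin{equation}\label{eq:lower}
  \text{each $s$-cylinder has probability at least }e^{-N(\hh(s)+O(\eps))}.
\end{equation}
Every point of $X^S$ is coded by some $s$-cylinder. The points coded by one $s$-cylinder lie in a translate of $CR(Ns)$, and their $E_c$-components lie in a ball of radius $Ce^{-\chi n_c(s)N}$.

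To prove (1), take $S=\CC$ and $V=\Pi E$. By \eqref{eq:ellipsoid} and \eqref{eq:lower}, the set $\Pi X$ is covered by $e^{N(\hh(s)+\dim V-\vv(s)+O(\eps))}$ balls of radius $e^{-N}$. Hence $\udim\Pi X\le\Delta(\Pi)$ by Lemma \ref{lem:LP}. For the other direction, use Lemma \ref{lem:coding}(3) with $n=\lceil N/(\chi M)\rceil$, and then \eqref{eq:upper} with $s=(1,\dots,1)$. This gives
\[
  \Pi\nu(z+e^{-N}\BB)\le e^{O(\eps)N}\,\Pi\mu(z+Ce^{-N}\BB)\le e^{-N(\Delta(\Pi)-O(\eps))}.
\]
The mass distribution principle shows that $\dim\Pi X\ge\Delta(\Pi)$.

To prove (2), write $X^S(z,\delta)=\{x\in X^S:|\Pi x-z|\le\delta\}$. We show the following by induction on $\#S$.
\begin{itemize}
\item[($*$)] For every $\eps'>0$ there is $L\ge1$ such that, for all small $\delta$ and all $z$, the set $X^S(z,\delta^L)$ can be covered by $\delta^{-\Theta-\eps'}$ balls of radius $\delta$.
\end{itemize}
The case $S=\CC$ gives the theorem, and the case $S=\varnothing$ is trivial. By (1) and Lemma \ref{lem:LP}, the set $S$ is filling exactly when the minimum of $\Psi$ over the unit cube is zero.

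Suppose first that $S$ is filling. We take $L=1$ and $\delta=e^{-N}$. By (1) and Lemma \ref{lem:LP}, applied to the identity map of $E^S$, there is $s$ with
\[
  \dim P_SX=\hh(s)+\sum_i(1-s_i)\dim E_i.
\]
By \eqref{eq:lower}, we have $\mu_S(x+CR(Ns))\ge e^{-N(\hh(s)+O(\eps))}$ for all $x\in X^S$. Let $\mu'$ be the convolution of $\mu_S$ with the normalized Lebesgue measure on $(C+1)R(Ns)$. Since $\delta\BB\subset R(Ns)$, the density of $\mu'$ on $x+\delta\BB$ is at least $\mu_S(x+CR(Ns))$ divided by the volume of $(C+1)R(Ns)$. Thus
\[
  \mu'(x+\delta\BB)\ge\delta^{\dim P_SX+O(\eps)}\qquad\text{for all }x\in X^S.
\]
On the other hand, $\Pi\mu'$ is an average of translates of $\Pi\mu_S$. By \eqref{eq:upper} with the shape $(1,\dots,1)$, it gives every ball of radius $C\delta$ mass at most $\delta^{\dim\Pi E^S-O(\eps)}$. So a family of disjoint balls of radius $\delta$ centered in $X^S(z,\delta)$ has at most $\delta^{-\Theta-O(\eps)}$ members. This proves ($*$).

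Suppose next that $S$ is not filling. Let $s$ minimize $\Psi$ over the unit cube. Then $s\ne0$, so $\vartheta=\chi n_c(s)\in(0,1]$ for some $c\in S$. Note that $s$, $c$, and $\vartheta$ do not depend on $\eps$. For this $s$, the right-hand side of \eqref{eq:upper} is $e^{-N(\hh(s)-O(\eps))}$. The $s$-cylinders that code a point of $X^S(z,e^{-N})$ are all mapped into one translate of $C\,\Pi R(Ns)$. By \eqref{eq:lower}, there are at most $e^{O(\eps)N}$ of them. As $\eps$ is arbitrary, the projection of $X^S(z,\delta)$ to $E_c$ can be covered by $\delta^{-o(1)}$ balls of radius $\delta^\vartheta$, uniformly in $z$.

Let $L'$ be given by ($*$) for $S\setminus\{c\}$ and $\eps'/2$, and put $L=(L'+1)/\vartheta$. The $E_c$-components of the points of $X^S(z,\delta^L)$ lie in $\delta^{-o(1)}$ balls of radius $\delta^{L'+1}$. If the component of $x$ lies in the ball with center $y$, then for small $\delta$ the rest of $x$ lies in $X^{S\setminus\{c\}}(z-\Pi y,\delta^{L'})$. Hence $X^S(z,\delta^L)$ is covered by $\delta^{-\Theta-\eps'/2-o(1)}$ balls of radius $\delta$, and the induction is complete.
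\end{proof}

\section{Discussion}\label{sec:discussion}

We first derive the statements of the introduction. We then treat hyperbolic pairs and give two examples.

\begin{proof}[Proof of Theorem \ref{thm:expanding}]
By Remark \ref{rem:independent}, Theorem \ref{main} applies to $X\times Y$, and there are two blocks. Write $g(y)=g_0y+z$ and put $\Pi(x,y)=x-g_0y$. Then $X\cap g(Y)$ is the image of the fiber $(X\times Y)\cap\Pi^{-1}(z)$ under the first coordinate map. Each non-empty $S$ has $\Pi E^S=\R^d$, so a single block contributes at most zero to $\Theta$. The set of both blocks is filling exactly when $\dim(X-g(Y))=d$, and then it contributes $\dim X+\dim Y-d$ by Remark \ref{rem:additive}. This proves the first part.

Conversely, suppose that $A^k$ and $B^l$ are conjugate. They are then conjugate over $\mathbb Q$, so $g_0B^l=A^kg_0$ for some non-singular integer matrix $g_0$. For large $n$, the set
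\[
  F=\Bigl\{\sum_{j\ge1}B^{-lnj}b_j:b_j\in\{0,(1,0,\dots,0)\}\Bigr\}
\]
is a strongly separated self-affine set with $0<\dim F\le C/n$. Let $X$ and $Y$ be the images in $\T^d$ of $\bigcup_{j<kn}A^jg_0F$ and $\bigcup_{j<ln}B^jF$. They are invariant sets of dimension $\dim F$, so the right-hand side of \eqref{eq:furstenberg} is zero for large $n$. But $g_0$ maps the image of $F$ in $\T^d$ into $X$. Hence $\dim(X\cap(g_0Y+v))>0$ for some $v\in\Z^d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:orbits}]
For an invariant set $X$ of $A$, let $X_n$ be the set of points whose forward orbit stays in the union of the closed dyadic cubes of side $2^{-n}$ that meet $X$. These invariant sets decrease to $X$, and they belong to a countable family that does not depend on $X$. Their entropies converge to that of $X$, by the variational principle and the upper semicontinuity of measure-theoretic entropy for expanding maps. Define $Y_n$ in the same way for an invariant set $Y$ of $B$.

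Suppose that the orbit closures $X$ and $Y$ of a point $x$ satisfy $\dim X+\dim Y<d$. By Theorem \ref{main}(1) and Lemma \ref{lem:LP}, the dimension is a continuous function of the entropy. So $\dim X_n+\dim Y_n<d$ for some $n$. Then $x$ lies in $X_n\cap Y_n$, which has dimension zero by Theorem \ref{thm:expanding}. There are only countably many such intersections.
\end{proof}

\begin{remark}
The case $r=1$ of Theorem \ref{main} shows that an invariant set $X$ of a totally irreducible expanding matrix has no exceptional slices in the sense of Marstrand: for every affine subspace $L$,
\[
  \udim(X\cap L)\le\max\{0,\dim X-\operatorname{codim}L\}.
\]
\end{remark}

For a hyperbolic matrix $A$, let $E_A^{\mathrm s}$ and $E_A^{\mathrm u}$ be its stable and unstable spaces, and let $X^{\mathrm s}$ and $X^{\mathrm u}$ be the corresponding projections of an invariant set $X$.

\begin{corollary}\label{cor:hyperbolic}
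Let $A$ and $B$ be irreducible hyperbolic $d\times d$ integer matrices whose $2d$ eigenvalues are pairwise multiplicatively independent. Let $X$ and $Y$ be invariant sets of $A$ and $B$, and let $g$ be an invertible affine map with linear part $g_0$. Then $\udim(X\cap g(Y))$ is at most the largest of the numbers
\[
  0,\qquad\dim X+\dim Y-d,\qquad\dim X^\sigma+\dim Y^\tau-\dim(E_A^\sigma+g_0E_B^\tau)\quad(\sigma,\tau\in\{\mathrm s,\mathrm u\}).
\]
In particular, it is zero if $\dim X+\dim Y\le1$. If each of the four sums $E_A^\sigma+g_0E_B^\tau$ is direct or equals $\R^d$, then \eqref{eq:furstenberg} holds.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to $\Pi(x,y)=x-g_0y$ and use Remark \ref{rem:additive}. If $S$ contains all the blocks of one matrix, then $\Pi E^S=\R^d$, and $S$ contributes at most $\dim X+\dim Y-d$. Otherwise $S$ contains at most one block of each matrix. A single block contributes at most zero, and a pair contributes one of the last four numbers. Such a number is non-positive if the sum is direct or if $\dim X+\dim Y\le1$. It is at most $\dim X+\dim Y-d$ if the sum is $\R^d$.
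\end{proof}

\begin{remark}
Corollary \ref{cor:hyperbolic} applies to the commuting automorphisms of $\T^3$ given by any two multiplicatively independent units of a non-Galois cubic field. Indeed, two different embeddings of such a field have only rational numbers in common. A relation between eigenvalues from different embeddings would therefore make one of the units a root of unity. Our results do not cover matrices with a pair of eigenvalues whose product is a root of unity, such as automorphisms of $\T^2$ and symplectic matrices.
\end{remark}

The first example shows that the second assertion of Theorem \ref{thm:expanding} can be stronger than \eqref{eq:furstenberg}.

\begin{example}\label{ex:jump}
The matrices
\[
  A=\begin{pmatrix}3&2\\1&3\end{pmatrix}\qquad\text{and}\qquad B=\begin{pmatrix}5&4\\2&5\end{pmatrix}
\]
have eigenvalues $3\pm\sqrt2$ and $5\pm2\sqrt2$, with the same two eigendirections in the same order. They are totally irreducible and expanding. Their determinants are $7$ and $17$, so they have no conjugate powers. Let $X$ and $Y$ be invariant sets of entropy $\log2$, for instance those generated by the digits $0$ and $(1,0)$. Solving \eqref{eq:LP} gives
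\[
  \dim X=1+\frac{\log2-\log(3-\sqrt2)}{\log(3+\sqrt2)}\approx1.156,\qquad
  \dim Y=\frac{\log2}{\log(5-2\sqrt2)}\approx0.894,
\]
and
\[
  \dim(X-Y)=\dim X+\frac{\log2}{\log(5+2\sqrt2)}\approx1.493.
\]
Thus $\dim X+\dim Y>2$, and yet $\udim(X\cap(Y+z))=0$ for every $z\in\R^2$.
\end{example}

The second example shows that some irreducibility assumption is needed.

\begin{example}
Let $A$ and $B$ be multiplication by $2$ and by $3$ on $\T^2$, and let $X=Y=\T\times\{0\}$. No powers of $A$ and $B$ are conjugate, but $\dim(X\cap Y)=1$ while $\dim X+\dim Y-2=0$.
\end{example}

\end{document}
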